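\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\ua}{\underline{\alpha}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\Def}{\mathsf{Def}}
\newcommand{\Jet}{\mathsf{Jet}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\length}{length}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{eg}{Example}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
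\numberwithin{equation}{section}

\title[Severi strata of singular hypersurfaces]{The optimal exponent for Severi strata of singular hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety of dimension $n\geq 2$, and put $\nu=\max(n,3)$. Consider the irreducible hypersurfaces of degree $d$ in $X$ with an arbitrary prescribed collection of isolated analytic singularity types. If the total Tjurina number is at most $c\,d^{\,2-2/\nu}$, we show that they form a nonempty, irreducible, normal variety of the expected dimension, and that every small deformation of the singularities occurs in the linear system. For every $X$ the exponent $2-2/\nu$ is optimal. For singularities of bounded size the same conclusions hold under a quadratic bound. This extends the irreducibility theorem of Li and Tzeng, which needs a linear bound, to all dimensions and to the largest possible order of magnitude.
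\end{abstract}
\maketitle

\section{Introduction}

Let $X\subset\PP^N$ be a smooth connected complex projective variety of dimension $n\geq2$, and let $L=\cO_X(d)$. Fix a nonempty collection $\ua=(\alpha_1,\ldots,\alpha_l)$ of analytic types of isolated hypersurface singularities. Write $\tau_i$ for their Tjurina numbers and $\tau=\sum\tau_i$. The \emph{Severi stratum} $V=V^{d,\ua}(X)\subset|L|$ consists of the irreducible hypersurfaces with exactly $l$ singular points, of types $\alpha_1,\ldots,\alpha_l$. Its expected codimension is $\tau$. The basic questions about it go back to Severi, Segre and Zariski. Is $V$ nonempty and of the expected dimension? Is it irreducible? Can the singular points be deformed independently inside $|L|$? For nodal plane curves the answers are due to Severi and Harris \cite{Ha}. The general problem is surveyed in \cite{GLSsurvey}.

Li and Tzeng \cite{LT} proved that on a surface the degree of $V$ is a universal polynomial in Chern numbers, and that $V$ is irreducible and smooth of codimension $\tau$. Rennemo \cite{Re} extended the enumerative statement to all dimensions. These theorems require $d$ to be larger than $\tau$. For plane curves, Greuel, Lossen and Shustin \cite{GLS} proved irreducibility under a condition of the form $\sum\tau_i^2\leq cd^2$, and Keilen \cite{Ke1,Ke2} obtained conditions of this kind on several other classes of surfaces. For a single singular point these criteria are again linear in $d$.

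In $\PP^n$, Shustin and Tyomkin \cite{ST} and du Plessis and Wall \cite{dPW} showed that for $d\geq5$ the linear system induces a versal deformation of the singularities if $\tau<4(d-1)$. The plane curve singularity $x^d+y^5$ shows that this bound is sharp. So the linear range cannot be passed by proving that the obstruction space vanishes on all of $V$. Gourevitch and Gourevitch \cite{GG} studied the first obstructed examples, and noted that a reduced component of the expected dimension is a useful substitute for versality.

We show that the good behaviour of $V$ persists far beyond the linear range, and we find the order of magnitude at which it stops.

\begin{theo}\label{thm:main}
Put $\nu=\max(n,3)$. There is a constant $c>0$, depending only on $X\subset\PP^N$, with the following property. Suppose that
\begin{equation}\label{eq:cond}
\sum_{i=1}^l \tau_i\cdot\min\bigl(\tau_i,\,d^{2/\nu}\bigr)\leq c\,d^2 .
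\end{equation}
Then $V^{d,\ua}(X)$ is nonempty, irreducible and normal, and it is a local complete intersection of codimension $\tau$ in $|L|$. At each of its points, the map from $|L|$ to the product of the miniversal deformation spaces of the singularities is flat. At a general point this map is smooth.
\end{theo}

Condition \eqref{eq:cond} holds if $\tau\leq c\,d^{2-2/\nu}$, and it also holds if $\sum\tau_i^2\leq c\,d^2$. Thus on surfaces of degree $d$ in $\PP^3$ one may prescribe any singularities with $\tau\leq c\,d^{4/3}$, or any number of nodes up to $c\,d^2$. On hypersurfaces in $\PP^4$ the first bound becomes $c\,d^{3/2}$. These exponents cannot be improved.

\begin{theo}\label{thm:sharp}
There is a constant $C$, depending only on $X\subset\PP^N$, such that for every large $d$ there is a collection $\ua$ with $\tau\leq C\,d^{2-2/\nu}$ for which $V^{d,\ua}(X)$ has a component of codimension less than $\tau$. If $n\geq3$, this stratum is reducible.
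\end{theo}

As in \cite{GLS} and \cite{LT}, we attach to each member of $V$ a finite scheme which determines its singularities. The members for which this scheme imposes independent conditions form an irreducible open subset, and the problem is to show that this subset is dense. Following the use of the Castelnuovo function by Barkats and in \cite{GLS}, we explain a dependence by a curve of small degree. For large singularities this curve can be very nonreduced, and its support can meet the singular locus in only one point. The new part of the proof is a lower bound for the number of conditions imposed by the existence of such a curve.

For a surface in $\PP^3$ with one singular point, the argument runs as follows. Let $m$ be a small multiple of $d^{1/3}$, and assume that $\tau$ is small compared with $dm$.

\begin{enumerate}
\item The singularity is determined by the scheme $Z$ defined by the cube of the Tjurina ideal. Its length is at most $15\tau$.
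\item If $Z$ imposes dependent conditions, then the forms of degree $d/2$ through $Z$ vanish on a curve $\Gamma$ of degree at most $m$.
\item Project the Tjurina scheme to a plane. One partial derivative of the equation, restricted to $\Gamma$, shows that the surfaces with a given projection exceed their expected dimension by only $O(m^2)$.
\item The projected scheme lies on a curve $g(t,y)=0$ of degree at most $m$ in $y$. Move it by the shears $y\mapsto y+u(t)$, with $\deg u$ of order $d/m$. The shears for which a curve $\Gamma$ can still exist depend on only $O(m^2)$ parameters.
\item The existence of $\Gamma$ therefore costs about $d/m$ parameters and gains only $O(m^2)$. Since $m^3$ is small compared with $d$, it cannot hold along a whole component of $V$.
\end{enumerate}

Our method does not compute the degree of $V$, and we do not claim that it equals the universal polynomial of \cite{LT} in the range \eqref{eq:cond}. We have not optimized $c$. Optimality refers to dimension and irreducibility; for the mere existence of plane curves a quadratic bound is known \cite{Sh}. Section \ref{sec:2} constructs $\Gamma$ and proves the estimate in step (4). Section \ref{sec:3} proves Theorem \ref{thm:main} and extends it to equisingular families. Section \ref{sec:4} proves Theorem \ref{thm:sharp}.

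\section{The construction of the base curve}\label{sec:2}

We begin with the facts from singularity theory that we need. Let $\cO$ be the ring of germs of holomorphic functions on $(\CC^n,0)$, with maximal ideal $\fm$. The Tjurina ideal $J$ of a germ $f\in\fm^2$ is generated by $f$ and its partial derivatives. The singularity is isolated when the Tjurina number $\dim\cO/J$ is finite.

Let $D=\{f=0\}$ be a member of $V$, and let $\cJ\subset\cO_X$ be the sheaf of its Tjurina ideals. The product $\Def(D)$ of the miniversal deformation spaces of its singular points is smooth of dimension $\tau$. The linear system induces a map of germs
\[
\kappa:(|L|,D)\longrightarrow\Def(D),
\]
whose differential is the restriction $H^0(L)/\langle f\rangle\to H^0(L\otimes\cO_X/\cJ)$. The stratum $V$ is locally closed, and with its natural scheme structure its germ at $D$ is $\kappa^{-1}(0)$; see \cite{GK}.

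\begin{lemm}\label{lem:det}
Let $f\in\fm^2$ have an isolated singularity, with Tjurina ideal $J$. If $f'\equiv f \pmod{J^3}$, then $f'$ has the same analytic type and the same Tjurina ideal as $f$. Moreover $\dim\cO/J^3\leq C_n\dim\cO/J$, where $C_n=\binom{n+3}{2}$.
\end{lemm}

\begin{proof}
Let $J_0$ be the ideal of partial derivatives of $f$. Tougeron's theorem \cite{To} says that adding an element of $\fm J_0^2$ to $f$ changes it only by a change of coordinates. Since $J^3\subset\fm f+\fm J_0^2$, the type of $f'$ is that of $f$. The Tjurina ideal of $f'$ is contained in $J$ and generates $J/J^2$, so it equals $J$. Finally, $J^k/J^{k+1}$ is an $\cO/J$-module with at most $\binom{n+k}{k}$ generators.
\end{proof}

The next lemma is a form of the theorem of Bigatti, Geramita and Migliore \cite{BGM} on flat stretches of an $h$-vector. We include the proof because our schemes are not reduced. It uses two results on a homogeneous ideal $I$, generated in degrees at most $k$, in a polynomial ring $R$.
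\begin{itemize}
\item (Macaulay, Gotzmann \cite{Go}.) If $\dim(R/I)_k=s\leq k$, then $\dim(R/I)_{k+1}\leq s$. If equality holds, then $I$ is $k$-regular and $\dim(R/I)_i=s$ for all $i\geq k$.
\item (Bayer and Stillman \cite[Theorem 1.10]{BS}.) If $h$ is a linear form such that $(I:h)_k=I_k$ and $(I,h)$ is $k$-regular, then $I$ is $k$-regular.
\end{itemize}
Ideal sheaves denoted by $\cI$ are always taken in $\PP^N$.

\begin{lemm}\label{lem:base}
Let $d\geq20$, and let $Z\subset\PP^N$ be a finite scheme of length at most $d^2/40$. There is a closed subscheme $B\supset Z$ of dimension at most one with the following properties. Let $\Gamma$ be obtained from $B$ by removing its isolated and embedded points, let $s=\deg\Gamma$, and let $Z_\Gamma$ be the union of the connected components of $Z$ supported on $\Gamma$. Then:
\begin{enumerate}
\item $H^1(\cI_B(d))=0$, and if $\Gamma$ is empty then $\cI_Z$ is $(d-1)$-regular;
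\item every form of degree at most $d/2$ which vanishes on the scheme $Z_\Gamma$ vanishes on the scheme $\Gamma$;
\item $s\leq d/8$ and $s\leq 4\length(Z_\Gamma)/d$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $R$ be the coordinate ring of $\PP^N$, let $I_Z$ be the saturated ideal of $Z$, and let $h$ be a general linear form. The Hilbert function $\Delta$ of $R/(I_Z,h)$ is the first difference of that of $Z$, so its values add up to $\length Z$. The interval $[d/2,3d/4]$ contains at least $d/5$ integers, so $\Delta\leq d/8$ at one of them. From there on $\Delta$ does not increase, by Macaulay's bound. It cannot drop at every step up to $d-1$. Hence
\[
\Delta(k)=\Delta(k+1)=s\leq d/8\qquad\text{for some $k$ with }d/2\leq k\leq d-2 .
\]
Let $I$ be the ideal generated by $(I_Z)_k$, and let $B$ be the scheme it defines. The Hilbert function of $R/(I,h)$ is $s$ in degree $k$ and at least $s$ in degree $k+1$. So it equals $s$ in all degrees $\geq k$, and $(I,h)$ is $k$-regular. It follows that $\dim B\leq1$ and $\deg\Gamma=s$. Also $(I:h)_k\subset(I_Z:h)_k=I_k$, so $I$ is $k$-regular. In particular $H^1(\cI_B(i))=0$ for $i\geq k-1$. If $B$ is finite, the same vanishing holds for its subscheme $Z$. This proves (1).

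By regularity $H^0(\cO_B(k))=R_k/I_k=R_k/(I_Z)_k$, which injects into $H^0(\cO_Z(k))$. This restriction map is a direct sum over the connected components of $B$. If $B'$ is the union of those of dimension one, then
\[
H^0(\cO_{B'}(k))\longrightarrow H^0(\cO_{Z_\Gamma}(k))
\]
is injective. This gives (2), after multiplying the form by a power of $h$. The map $H^0(\cO_{B'}(k))\to H^0(\cO_\Gamma(k))$ is onto, so $\length Z_\Gamma\geq h^0(\cO_\Gamma(k))$. A general hyperplane section of $\Gamma$ has length $s$, and so imposes $s$ independent conditions on forms of each degree $\geq s-1$. Therefore $h^0(\cO_\Gamma(k))\geq s(k-s)\geq sd/4$, which proves (3).
\end{proof}

\begin{defn}
For each $Z$ we fix one such $B$, and call $\Gamma$ the \emph{base curve} of $Z$.
\end{defn}

\begin{eg}
Let $Z\subset\PP^2$ be defined in affine coordinates by $t^d=y^m=0$, with $m\leq d/40$. The forms of degree less than $d$ through $Z$ are the multiples of $y^m$. So $\Gamma$ is a line with multiplicity $m$, although $Z$ is supported at one point.
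\end{eg}

The base curve controls the dependence of those subschemes of $Z$ which lie on a suitable hypersurface of degree close to $d$.

\begin{lemm}\label{lem:coker}
In the situation of Lemma \ref{lem:base}, let $W\subset Z$ be a subscheme. Suppose that a form $F$ of degree $d+b$ vanishes on $W$, but not at the generic point of any component of $\Gamma$. Then $h^1(\cI_W(d))\leq h^1(\cO_\Gamma(-b))$.
\end{lemm}

\begin{proof}
Since $H^1(\cI_B(d))=0$, the space $H^1(\cI_W(d))$ injects into $H^1((\cI_W/\cI_B)(d))$. Multiplication by $F$ is a map $\cO_B(-b)\to(\cI_W/\cI_B)(d)$ whose kernel and cokernel have finite length. It is therefore surjective on $H^1$. Finally $H^1(\cO_B(-b))=H^1(\cO_\Gamma(-b))$.
\end{proof}

A nonreduced curve can depend on too many parameters for our dimension count. We therefore keep only one linear functional on it.

\begin{lemm}\label{lem:eta}
Let $\nu\geq3$, and let $\Gamma\subset\PP^N$ be a curve of degree $s\geq1$ without isolated or embedded points. Choose successively general linear forms $\lambda_0,\ldots,\lambda_{\nu-1}$, and put
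\begin{equation}\label{eq:coord}
t=\lambda_1/\lambda_0,\qquad y=(y_1,\ldots,y_{\nu-2})=(\lambda_2/\lambda_0,\ldots,\lambda_{\nu-1}/\lambda_0).
\end{equation}
Then there are a $\CC[t]$-linear map $\eta:\CC[t,y]\to\CC[t]$ and an integer $0\leq j<s$ such that
\begin{equation}\label{eq:eta}
\deg\eta(y^\beta)\leq|\beta|\ \text{ for all }\beta,\qquad
\eta(y_1^i)=0\ \text{ for }i<j,\qquad \eta(y_1^j)\neq0 .
\end{equation}
Moreover $\eta$ kills every polynomial which vanishes on the scheme $\Gamma$, and
\[
h^1(\cO_\Gamma(-b))\leq s(j+b)\qquad\text{for all }b\geq0 .
\]
\end{lemm}

\begin{proof}
The map $(\lambda_0:\lambda_1):\Gamma\to\PP^1$ is finite and flat, so the direct image of $\cO_\Gamma$ is a bundle $\bigoplus_{i=1}^s\cO(-a_i)$. Let $a=\max a_i$. The trace on a reduced irreducible component of $\Gamma$ is a nonzero map from this bundle to $\cO_{\PP^1}$, so $a\geq0$.

Let $\eta$ be restriction to $\Gamma$ followed by projection to a summand $\cO(-a)$, trivialized over $\lambda_0\neq0$. A form of degree $i$ goes to a section of $\cO(i-a)$. Hence $\deg\eta(y^\beta)\leq|\beta|-a$, and $\eta(y^\beta)=0$ if $|\beta|<a$.

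The generic fibre of $\Gamma\to\PP^1$ is given by a $\CC(t)$-algebra of dimension $s$, generated by the affine coordinates of $\PP^N$. It is spanned by the polynomials of degree at most $s-1$, and hence by the powers $(\lambda/\lambda_0)^{s-1}$ with $\lambda$ linear. So $\eta(y_1^{s-1})\neq0$ for general $\lambda_2$. Let $j$ be minimal with $\eta(y_1^j)\neq0$. Then $a\leq j<s$, and
\[
h^1(\cO_\Gamma(-b))=\sum_i\max(a_i+b-1,0)\leq s(j+b).\qedhere
\]
\end{proof}

We now count the conditions which such a functional imposes on a map from a finite scheme to $\CC^{\nu-1}$. Let $A$ be a finite-dimensional commutative $\CC$-algebra. A map $\operatorname{Spec}A\to\CC^{\nu-1}$ is a point $\psi\in A^{\nu-1}$, and a polynomial $g\in\CC[t,y]$ has a value $g(\psi)\in A$.

\begin{defn}\label{def:special}
Let $0\leq j\leq d/2$. A point $\psi\in A^{\nu-1}$ is \emph{$j$-special} if there is a $\CC[t]$-linear map $\eta$, from the polynomials of degree at most $d$ in $y$ to $\CC[t]$, which satisfies \eqref{eq:eta} and
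\[
\eta(y_1^i g^3)=0\qquad\text{whenever }0\leq i\leq j,\quad \deg g\leq d/6,\quad g(\psi)=0 .
\]
\end{defn}

Both $\eta$ and $g$ range over spaces of finite dimension, so the $j$-special points form a constructible set. The proof of the next proposition uses an auxiliary polynomial found by counting coefficients, as in transcendence theory.

\begin{prop}\label{prop:key}
For each $\nu\geq3$ there are constants $c_0,C_0>0$ with the following property. Let $m$ be a positive integer, put $P=m^{\nu-2}$, and assume that
\[
C_0\,m^\nu\leq d,\qquad \dim A\leq c_0\,dP,\qquad 0\leq j<P .
\]
Then the $j$-special points have codimension at least $c_0\,d\,(j+m)/m^2$ in $A^{\nu-1}$.
\end{prop}

\begin{proof}
We take $C_0\geq20$, so that $j,m\leq d/20$, and $c_0=1/(480\,(\nu-2)!)$. Let $Y$ be an irreducible locally closed set of $j$-special points, and fix $\psi\in Y$. We shall construct a polynomial $g\neq0$ with $g(\psi)=0$, and a vector space $U$ of shears of $\CC^{\nu-1}$. For $u\in U$ we write $\psi_u$ for $\psi$ followed by the shear, and $g_u$ for $g$ composed with the inverse shear. Thus $g_u(\psi_u)=0$. Below, $C_1$ denotes a constant depending only on $\nu$.

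\smallskip
\emph{Case 1: $j\leq m$.} The polynomials of degree at most $d/20$ in $t$ and at most $m$ in $y$ form a space of dimension at least $dP/(20\,(\nu-2)!)>\dim A$. So one of them, $g\neq0$, vanishes at $\psi$. Let $g_\rho$ be its homogeneous part of highest degree $\rho$ in $y$, and choose $a\in\CC^{\nu-2}$ with $g_\rho(t,-a)\neq0$. Let $U$ be the space of polynomials $u(t)$ of degree at most $d/(20m)$, acting by $(t,y)\mapsto(t,y+ua)$. Then $g_u=g(t,y-ua)$ has degree at most $d/10$. If $\psi_u$ is $j$-special, with functional $\eta$, then
\begin{equation}\label{eq:sys1}
\eta(y_1^j g_u^3)=0 .
\end{equation}
This involves only the polynomials $\eta(y^\beta)$ with $|\beta|\leq4m$. By \eqref{eq:eta} they have at most $(4m+1)^{\nu-1}\leq C_1Pm$ coefficients altogether.

For fixed $\eta$, \eqref{eq:sys1} is a system of equations of degree at most $3\rho$ in the coefficients of $u$. Its homogeneous part of degree $3\rho$ is
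\[
\bigl(g_\rho(t,-a)\,u^\rho\bigr)^3\,\eta(y_1^j),
\]
which is nonzero for every $u\neq0$.

\smallskip
\emph{Case 2: $j>m$.} Then $\nu\geq4$, because $j<P$. Write $y=(z,w)$, with $z=y_1$, and put $r=\lceil(P/j)^{1/(\nu-3)}\rceil$. We have
\[
1\leq r\leq m,\qquad P\leq j\,r^{\nu-3}\leq 2^{\nu-3}P .
\]
The polynomials of degree at most $d/20$ in $t$, at most $j/6$ in $z$ and at most $r$ in $w$ form a space of dimension at least $dP/(120\,(\nu-3)!)>\dim A$. So one of them, $g\neq0$, vanishes at $\psi$. Let $g_\rho$ be its homogeneous part of highest degree $\rho$ in $w$, and choose $a\in\CC^{\nu-3}$ with $g_\rho(t,z,-a)\neq0$.

Let $U$ be the space of polynomials $u(t,z)$ of degree at most $d/(20r)$ in $t$ and at most $j/(6r)$ in $z$, acting by $(t,z,w)\mapsto(t,z,w+ua)$. Then $g_u=g(t,z,w-ua)$ has degree at most $j/3$ in $z$, and total degree at most $d/10+j/3+r\leq d/6$. If $\psi_u$ is $j$-special, with functional $\eta$, then
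\begin{equation}\label{eq:sys2}
\eta(z^i g_u^3)=0\qquad(0\leq i\leq j).
\end{equation}
This involves only the polynomials $\eta(z^iw^\beta)$ with $i\leq2j$ and $|\beta|\leq3r$. They have at most
\[
(2j+1)(3r+1)^{\nu-3}(2j+3r+1)\leq C_1Pj
\]
coefficients altogether.

For fixed $\eta$, the equations \eqref{eq:sys2} have degree at most $3\rho$ in $u$. Their homogeneous parts of degree $3\rho$ are $\eta(z^ip)$, where $p=(g_\rho(t,z,-a)\,u^\rho)^3$. If $u\neq0$, then $p\in\CC[t,z]$ is nonzero, of some degree $k\leq j$ in $z$, with leading coefficient $p_k(t)$. By \eqref{eq:eta},
\[
\eta(z^{j-k}p)=p_k(t)\,\eta(z^j)\neq0 .
\]

\smallskip
In both cases, for fixed $\eta$, the homogeneous parts of degree $3\rho$ have no common zero $u\neq0$. The system thus has no solution at infinity, and so it has only finitely many solutions in $U$. Letting the relevant coefficients of $\eta$ vary, we find that
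\[
\dim\{u\in U:\psi_u\in Y\}\leq C_1P(j+m).
\]
On the other hand, this set is the preimage of $Y$ under the affine map $u\mapsto\psi_u$, and it contains $0$. So its dimension is at least $\dim U-\codim Y$. We have $\dim U\geq d/(20m)$ in Case 1 and $\dim U\geq dj/(120r^2)$ in Case 2. In both cases
\[
\codim Y\geq\Bigl(\frac{d}{240\,m^2}-C_1P\Bigr)(j+m).
\]
Since $Pm^2=m^\nu\leq d/C_0$, the proposition follows once $C_0\geq480\,C_1$.
\end{proof}

\section{Main results}\label{sec:3}

We now apply these estimates to the Severi strata. Condition \eqref{eq:cond} implies $\tau\leq cd^2$ and $d\geq c^{-1/2}$. By decreasing $c$ we may therefore assume that $d$ is as large as we like. In particular we assume that $d\geq20$, that $C_n\tau\leq d^2/40$, that the ideal of $X$ is generated in degrees at most $d/2$, and that all sections of $\cO_X(i)$ with $i\geq d$ come from forms on $\PP^N$.

Choose a germ $f_i\in\cO$ of type $\alpha_i$, with Tjurina ideal $J_i$. Put $A_i=\cO/J_i$ and $A=\prod A_i$, so that $\dim A=\tau$. Choose any $q$ with $\fm^{q+1}\subset J_i^3$ for all $i$, and put $\Jet=(\cO/\fm^{q+1})^l$.

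Let $\cG$ be the variety of $l$-tuples $\gamma$ of $q$-jets of pairs $(\varphi_i,\theta_i)$. Here $\varphi_i:(\CC^n,0)\to(X,p_i)$ is a local isomorphism, the points $p_i$ are distinct, and $\theta_i$ is a trivialization of $\varphi_i^*L$. The variety $\cG$ is smooth and irreducible. Consider the morphism
\[
\Phi:H^0(L)\times\cG\longrightarrow\Jet,\qquad
\Phi(f,\gamma)=\bigl(\theta_i(\varphi_i^*f)\bigr)_{i=1}^l .
\]
A tangent vector to the source consists of a section $\dot f$ and, at each $p_i$, the $q$-jets of a vector field $v_i$ and of a function $a_i$. If we identify $\Jet$ with the jets at the points $p_i$ by means of $\gamma$, then
\begin{equation}\label{eq:dPhi}
d\Phi(\dot f,v,a)=\bigl(\dot f+v_i(f)+a_if\bigr)_{i=1}^l .
\end{equation}

Let $\tV$ be the subset of $\Phi^{-1}(f_1,\ldots,f_l)$ on which $\{f=0\}$ is irreducible and smooth away from the $p_i$. It is open in this fibre, because integrality is an open condition and the total Tjurina number is upper semicontinuous. Every component of $\tV$ has dimension at least
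\[
e=h^0(L)+\dim\cG-\dim\Jet .
\]
By Lemma \ref{lem:det} there is a surjection $\tV\to V$. Its fibres are all isomorphic, since they depend only on the analytic types of the singular points.

For $\gamma\in\cG$, let $Z(\gamma)\subset X$ be the finite scheme defined at $p_i$ by the image of $J_i^3$ under $\varphi_i$. Its length at $p_i$ is at most $C_n\tau_i$. For $(f,\gamma)\in\tV$ it is the scheme defined by $\cJ^3$, and so it depends only on $f$. Let $\cG^\circ\subset\cG$ be the open set on which $\cI_{Z(\gamma)}$ is $(d-1)$-regular. Let $\tV^\circ\subset\tV$ and $V^\circ\subset V$ be the corresponding open sets.

The following lemma is the usual fibration argument, as in \cite{GLS} and \cite[Section 4]{LT}.

\begin{lemm}\label{lem:good}
If $\cG^\circ$ is nonempty, then $V^\circ$ is nonempty and irreducible. The map $\kappa$ is smooth at every point of $V^\circ$, and $\Phi$ is smooth at every point of $\tV^\circ$.
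\end{lemm}

\begin{proof}
Over $\cG^\circ$ the restriction from $H^0(L)$ to $Z(\gamma)$ is onto. This gives the two smoothness statements, the second by \eqref{eq:dPhi}. It also shows that the pairs $(f,\gamma)$ with $\gamma\in\cG^\circ$ and
\[
\theta_i(\varphi_i^*f)\equiv f_i\pmod{J_i^3}\qquad(1\leq i\leq l)
\]
form an affine bundle over $\cG^\circ$, which is irreducible. Consider its open subset on which $\{f=0\}$ is irreducible and smooth away from the $p_i$. By Lemma \ref{lem:det} this subset maps onto $V^\circ$.

It remains to see that the subset is nonempty. Take any $(f,\gamma)$ in the bundle. Since $\cI_{Z(\gamma)}(d-1)$ is globally generated, the system spanned by $f$ and $H^0(\cI_{Z(\gamma)}(d))$ is very ample on $X\setminus Z(\gamma)$. By Bertini's theorems a general member is smooth and irreducible there. A multiple of its equation lies in the bundle.
\end{proof}

Fix an integer $b\geq2n-1$ such that $K_X^{-1}(b-2n+1)$ is globally generated. In the next proposition only, $\nu$ may be any integer with $3\leq\nu\leq n+1$; the value $n+1$ will be used in Section \ref{sec:4}.

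For a tuple $\lambda=(\lambda_0,\ldots,\lambda_{\nu-1})$ of linear forms, define $t$ and $y$ by \eqref{eq:coord}. Let $\cG_\lambda\subset\cG$ be the open set on which these $\nu-1$ functions are regular and have independent differentials at every $p_i$. Pulling them back by the $\varphi_i$ and reducing modulo the $J_i$ gives a submersion
\[
\psi_\lambda:\cG_\lambda\longrightarrow A^{\nu-1}.
\]

\begin{prop}\label{prop:special}
Let $3\leq\nu\leq n+1$, and assume \eqref{eq:cond} with $c$ sufficiently small. There is a finite list of constructible subsets of $A^{\nu-1}$ with the following property. Let $\gamma\in\cG\setminus\cG^\circ$, let $\Gamma$ be the base curve of $Z(\gamma)$, and choose $\lambda$ as in Lemma \ref{lem:eta}, with $\gamma\in\cG_\lambda$. Then $\psi_\lambda(\gamma)$ lies in a member $\cB$ of the list such that
\begin{equation}\label{eq:codim}
\codim\cB\geq h^1(\cO_\Gamma(-b))+2 .
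\end{equation}
In particular $\cG^\circ$ is nonempty.
\end{prop}

\begin{proof}
By Lemma \ref{lem:base}(1) the degree $s$ of $\Gamma$ is positive. Let $S=\{i:p_i\in\Gamma\}$ and $\tau_S=\sum_{i\in S}\tau_i$. Take $\eta$ and $j$ from Lemma \ref{lem:eta}. Then
\begin{equation}\label{eq:s}
j<s\leq 4C_n\tau_S/d,\qquad h^1(\cO_\Gamma(-b))\leq s(j+b).
\end{equation}
Our set $\cB$ will depend only on $S$, $s$ and $j$.

By \eqref{eq:cond}, the $\tau_i$ which exceed $d^{2/\nu}$ have sum at most $cd^{2-2/\nu}$, and the others have sum of squares at most $cd^2$. The Cauchy--Schwarz inequality gives
\[
\tau_S\leq c\,d^{2-2/\nu}+d\sqrt{c\,|S|}.
\]
So one of the following two cases occurs.

\smallskip
\emph{Case 1: $\tau_S\leq2c\,d^{2-2/\nu}$.} Fix $\varepsilon>0$ with $C_0\varepsilon^\nu\leq1$ and $2\varepsilon^\nu\leq c_0$. Put $m=\lfloor\varepsilon d^{1/\nu}\rfloor$ and $P=m^{\nu-2}$. If $c$ is small, then $m\geq b$, $\tau_S\leq c_0dP$, and $s\leq P$ by \eqref{eq:s}. Let $A_S=\prod_{i\in S}A_i$, and let $\psi$ be the image of $\psi_\lambda(\gamma)$ in $A_S^{\nu-1}$.

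Suppose that $\deg g\leq d/6$ and $g(\psi)=0$. Then $g(t,y)^3$ has degree at most $d/2$ and vanishes on $Z(\gamma)_\Gamma$. By Lemma \ref{lem:base}(2) it vanishes on $\Gamma$, so $\eta$ kills all its multiples. Thus $\psi$ is $j$-special. Let $\cB$ be the preimage in $A^{\nu-1}$ of the set of $j$-special points of $A_S^{\nu-1}$. Proposition \ref{prop:key} gives
\[
\codim\cB\geq\frac{c_0d}{m^2}\,(j+m)\geq2P(j+m)\geq s(j+b)+2 .
\]

\smallskip
\emph{Case 2: $\tau_S\leq2d\sqrt{c\,|S|}$.} By \eqref{eq:s} we have $|S|\geq s^2/(64\,C_n^2c)$. The functions $(t,y_1)$ send $\Gamma$, and hence the points $p_i$ with $i\in S$, into a plane curve of degree $s$. Let $\cB\subset A^{\nu-1}$ be the set of maps whose first two coordinates send the closed points indexed by $S$ into some plane curve of degree $s$. Each point imposes one condition, and the curve depends on $s(s+3)/2$ parameters. For small $c$,
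\[
\codim\cB\geq|S|-\tfrac12s(s+3)\geq s(s+b)+2 .
\]

\smallskip
This proves \eqref{eq:codim}. The forms $\lambda_i$ can always be chosen with rational coefficients. So $\cG\setminus\cG^\circ$ is covered by countably many sets $\psi_\lambda^{-1}(\cB)$, each constructible of positive codimension. These cannot cover the complex variety $\cG$.
\end{proof}

From now on $\nu=\max(n,3)$ again.

\begin{prop}\label{prop:bad}
Assume \eqref{eq:cond} with $c$ sufficiently small. Then $\dim(\tV\setminus\tV^\circ)\leq e-2$.
\end{prop}

\begin{proof}
Let $(f,\gamma)\in\tV\setminus\tV^\circ$ and $D=\{f=0\}$. Let $\Gamma$ be the base curve of $Z(\gamma)$; it lies in $X$ by Lemma \ref{lem:base}(2). Choose $\lambda$ general. We claim that the fibre of $(f,\gamma)\mapsto\psi_\lambda(\gamma)$ on $\tV$ has, at our point, dimension at most
\begin{equation}\label{eq:fibre}
e-(\nu-1)\tau+h^1(\cO_\Gamma(-b)).
\end{equation}

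A tangent vector $(\dot f,v,a)$ to $H^0(L)\times\cG$ is killed by $d\psi_\lambda$ exactly when all the functions $v_i(t)$ and $v_i(y_k)$ lie in $\cJ$. These are $(\nu-1)\tau$ independent linear conditions. Define an ideal $\cK\subset\cO_X$, cosupported at the $p_i$, by
\[
\cK=\langle f\rangle+\cJ^2\quad\text{if }n=2,\qquad
\cK=\langle f,\partial f/\partial\xi\rangle+\cJ^2\quad\text{if }n\geq3 .
\]
For $n=2$ the functions $(t,y)$ are local coordinates at $p_i$. For $n\geq3$ we have completed them to local coordinates $(t,y,\xi)$. By \eqref{eq:dPhi}, $d\Phi$ maps the kernel of $d\psi_\lambda$ onto the subspace of $\Jet$ spanned by $H^0(L)$ and $\cK$. Let $W\subset Z(\gamma)$ be the scheme defined by $\cK$. This subspace has codimension at most $h^1(\cI_W(d))$. So the Zariski tangent space of the fibre has dimension at most
\[
e-(\nu-1)\tau+h^1(\cI_W(d)).
\]
By Lemma \ref{lem:coker}, it is enough to find a section $F$ of $\cK(d+b)$ which is nonzero at the generic point of each component of $\Gamma$.

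If $n=2$, then $D$ is an integral curve of degree at least $d>\deg\Gamma$. It contains no component of $\Gamma$, and we take $F$ to be $f$ times a general form of degree $b$.

If $n\geq3$, consider
\[
\omega=\lambda_0^{\,d+2n-1}\;\mathrm{d}(f/\lambda_0^d)\wedge\mathrm{d}t\wedge\mathrm{d}y_1\wedge\cdots\wedge\mathrm{d}y_{n-2}.
\]
It is a regular section of $K_X(d+2n-1)$, and it vanishes on $W$. If a component of $\Gamma_{\mathrm{red}}$ lies in $D$, then $D$ is smooth at its general point, since the singularities of $D$ are isolated. As $\lambda$ is general, $\omega$ is nonzero at that point. We take $F=\sigma\omega+\sigma'f$, where $\sigma$ is a general section of $K_X^{-1}(b-2n+1)$ and $\sigma'$ is a general form of degree $b$. This proves \eqref{eq:fibre}.

We may again choose $\lambda$ with rational coefficients. By Proposition \ref{prop:special} and \eqref{eq:fibre}, our point belongs to one of countably many sets of the following kind: the points of $\tV$ which $\psi_\lambda$ sends into $\cB$, and at which its fibre has dimension at most
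\[
e-(\nu-1)\tau+\codim\cB-2=e-2-\dim\cB .
\]
Each such set is constructible of dimension at most $e-2$. A complex algebraic set covered by countably many of them satisfies the same bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:special} and Lemma \ref{lem:good}, $V^\circ$ is nonempty, irreducible, and smooth of codimension $\tau$, and $\tV^\circ$ has pure dimension $e$. Every component of $\tV$ has dimension at least $e$. So Proposition \ref{prop:bad} shows that $\tV^\circ$ is dense in $\tV$. Hence $V^\circ$ is dense in $V$, and $V$ is irreducible of codimension $\tau$.

At any $D\in V$, the map $\kappa$ is a map of smooth germs whose fibre has codimension equal to the dimension of the target. So $\kappa$ is flat, and $V$ is a local complete intersection. The fibres of $\tV\to V$ all have the same dimension, so $V\setminus V^\circ$ has codimension at least two in $V$. By Serre's criterion $V$ is normal. Smoothness of $\kappa$ along $V^\circ$ is part of Lemma \ref{lem:good}.
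\end{proof}

The first consequence answers the deformation problem, and shows that the enumerative problem of \cite{LT} is well posed, throughout the range \eqref{eq:cond}.

\begin{coro}
Assume the hypothesis of Theorem \ref{thm:main}.
\begin{enumerate}
\item For every $D\in V$, every point of $\Def(D)$ sufficiently close to the origin is the image under $\kappa$ of a member of $|L|$ close to $D$.
\item A general $\tau$-dimensional linear subsystem of $|L|$ contains a finite, nonzero number of members of $V$. As the subsystem varies, their monodromy group is the full symmetric group.
\end{enumerate}
\end{coro}

\begin{proof}
Flat maps of complex spaces are open, which gives (1). The monodromy group of a general zero-dimensional linear section of an irreducible complex projective variety is the full symmetric group \cite[Chapter III, \S1]{ACGH}. Applied to the closure of $V$, this gives (2).
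\end{proof}

Analytic types may also be allowed to vary. For $1\leq i\leq l$, let $\Sigma_i\subset\cO/\fm^{q+1}$ be an irreducible locally closed set of jets of singularities with a fixed Milnor number $\mu_i$, where $q\geq3\mu_i$. Assume that $\Sigma_i$ is invariant under changes of coordinates and multiplication by units. Ordinary multiple points and topological types of plane curve singularities are examples.

\begin{coro}
Suppose that \eqref{eq:cond} holds with $\mu_i$ in place of $\tau_i$. Then the irreducible members of $|L|$ with exactly $l$ singular points, whose jets lie in $\Sigma_1,\ldots,\Sigma_l$, form a nonempty irreducible set of codimension $\sum_i(\codim\Sigma_i-n)$.
\end{coro}

\begin{proof}
Call this set $V^\Sigma$, and put $\Sigma=\prod\Sigma_i\subset\Jet$. Tjurina numbers do not exceed Milnor numbers, so Theorem \ref{thm:main} applies to the analytic types of every point of $\Sigma$. Let $\Omega\subset\Phi^{-1}(\Sigma)$ be the subset on which $\{f=0\}$ is irreducible and smooth away from the $p_i$. It is open, by semicontinuity of the total Milnor number. The fibres of $\Omega\to\Sigma$ are the sets $\tV$, which we have shown to be nonempty of dimension $e$. So $\Phi$ is flat along $\Omega$, and $\Omega\to\Sigma$ is open.

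Take two nonempty open subsets of $V^\Sigma$. Their preimages in $\Omega$ have nonempty open images in $\Sigma$, and these images intersect. Hence the two subsets meet a common analytic stratum. That stratum is irreducible, so they meet each other. Thus $V^\Sigma$ is irreducible. Finally, $\Omega$ has codimension $\codim\Sigma$ in $H^0(L)\times\cG$, and its nonempty fibres over $H^0(L)$ have dimension $\dim\cG-nl$. This gives the codimension.
\end{proof}

\section{Reducibility of Severi strata of singular hypersurfaces}\label{sec:4}

It remains to prove Theorem \ref{thm:sharp}. We use monomial ideals which are long in one direction. Many of the conditions for lying in such an ideal concern monomials of degree greater than $d$, and polynomials of degree $d$ satisfy them for free. For $n=2$ the construction enlarges the obstructed example of \cite{dPW}.

Let $\pi:X\to\PP^n$ be a general linear projection, and let $l$ be its degree. Choose affine coordinates $t,y_1,\ldots,y_{n-2},x$ on $\PP^n$ such that $\pi$ is \'etale over the origin $o$, and the hyperplane $x=0$ pulls back to a smooth divisor. Fix $b'\geq0$ for which there is an injection $\pi_*\cO_X\to\cO(b')^{\oplus l}$ that is an isomorphism at $o$. It suffices that $(\pi_*\cO_X)^\vee(b')$ be globally generated. These choices do not depend on $d$.

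\begin{lemm}\label{lem:excess}
Let $\fa$ be a monomial ideal of finite colength in the affine coordinates. Let $\delta$ be the number of monomials of degree greater than $d+b'$ which are not in $\fa$. Suppose that, for large $q$, the space of $q$-jets of maps $(\CC^n,0)\to\CC^n$ has a linear subspace of codimension $\sigma<\delta$ which contains the identity, and whose members fix the origin and pull $\fa$ back into $\fa$.

Let $g\in\fa$ have degree at most $d$, and regard it as a section of $\cO(d)$. Suppose that $D=\{\pi^*g=0\}$ is irreducible, with singular locus $\pi^{-1}(o)$. Then the Severi stratum containing $D$ has codimension less than $\tau$ at $D$.
\end{lemm}

\begin{proof}
Form $\Phi$ as in Section \ref{sec:3}, with $f_i=g$ for all $i$ and $\fm^{q+1}\subset\fa$. Let $\gamma$ be given by the $l$ local inverses of $\pi$ at $o$ and the affine trivialization of $\cO(d)$. Then $(\pi^*g,\gamma)\in\tV$.

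Suppose that $V$ has codimension at least $\tau$ at $D$. By \eqref{eq:dPhi}, the fibres of $\tV\to H^0(L)$ have dimension at most $\dim\cG-\dim\Jet+\tau$. So $\tV$ has dimension at most $e$ at $(\pi^*g,\gamma)$, and $\Phi$ is flat there. If $k$ is the colength of $\fa$, then $\Phi^{-1}\bigl((\fa/\fm^{q+1})^l\bigr)$ has codimension $lk$ at this point.

On the other hand, $H^0(L)$ embeds in $H^0(\PP^n,\cO(d+b'))^{\oplus l}$. So the sections which lie in $\pi^*\fa$ form a subspace of codimension at most $l(k-\delta)$. Take any such section, compose the local inverses of $\pi$ with invertible jets from the given subspace, and take arbitrary trivializations. This gives an irreducible subset of $\Phi^{-1}\bigl((\fa/\fm^{q+1})^l\bigr)$ through $(\pi^*g,\gamma)$, of codimension at most $l(k-\delta)+l\sigma<lk$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
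Put $m=\lceil C'd^{1/\nu}\rceil$, where $C'$ is a large constant, and let $d$ be large.

\smallskip
\emph{The case $n\geq3$.} Give $t$ the weight $1/(2d-2)$, each $y_i$ the weight $1/m$, and $x$ the weight $1/2$. Let $\fa$ be spanned by the monomials of weight at least one. It is preserved by the jets which replace each coordinate by a combination of monomials of at least its own weight. If $M$ is the number of monomials of weight less than $1/2$, these jets have codimension
\[
\sigma=M+(n-2)\lceil(2d-2)/m\rceil+1 .
\]

We exhibit two disjoint sets of monomials outside $\fa$ of degree greater than $d+b'$. The first consists of the products of $t^{d-1}$ with a monomial of weight less than $1/2$ and degree greater than $b'+1$. There are $M-O(1)$ of these. The second consists of the $t^iy^\beta$ with $i\leq d-2$, $|\beta|\leq m/2$ and $i+|\beta|>d+b'$. For each $\beta$ with $m/4\leq|\beta|\leq m/2$ there are at least $m/4-b'-2$ values of $i$. So
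\[
\delta\geq M+c'm^{n-1}-O(1),
\]
where $c'>0$ depends only on $n$. If $C'$ is large, then $\delta>\sigma$.

Let $g$ be a general member of $\fa$ of degree at most $d$, and let $\Lambda\subset\PP^n$ be the line $x=y=0$. Since $x^2$ and the $y_i^m$ lie in $\fa$, Bertini's theorem shows that $D$ is smooth outside $\pi^{-1}(\Lambda)$. The only monomial in $\fa$ of degree at most $d$ which does not vanish doubly on $\Lambda$ is $xt^{d-1}$. It has degree exactly $d$, and the homogeneous coordinate $t$ vanishes on $\Lambda$ only at $o$. The divisor $x=0$ on $X$ is smooth, so $D$ is smooth along $\pi^{-1}(\Lambda\setminus o)$. Thus the singular locus of $D$ is $\pi^{-1}(o)$. Being connected and normal, $D$ is irreducible.

The Milnor number of $g$ at $o$ is at most that of
\[
x^2+xt^{d-1}+y_1^m+\cdots+y_{n-2}^m,
\]
which is $(2d-3)(m-1)^{n-2}$. So $\tau\leq Cd^{2-2/n}$, and Lemma \ref{lem:excess} gives a component of $V$ of codimension less than $\tau$.

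For large $d$ these singularities satisfy \eqref{eq:cond} with $n+1$ in place of $\nu$, for any fixed $c$. By Proposition \ref{prop:special} and Lemma \ref{lem:good}, $V$ has a nonempty open subset of codimension $\tau$. Hence $V$ is reducible.

\smallskip
\emph{The case $n=2$.} Put $k=\lceil2d/m\rceil$ and $\fa=\langle t^d\rangle+\langle x,t^k\rangle^m$. This ideal is preserved by the jets which send $x$ into $\langle x,t^k\rangle$ and $t$ into $\langle t,x^m\rangle$. They have codimension $\sigma=k+m$. The monomials $x^at^i$ with $a\leq m/2$ and $i<d$ are not in $\fa$. So $\delta\geq m^2/8-O(m)$, and $\delta>\sigma$ if $C'$ is large.

The members of $\fa$ of degree at most $d$ include $t^d$ and the multiples of $x^m$. They have no base point other than $o$, and they define a map which is birational onto its image. By Bertini's theorems, for general $g$ the curve $D$ is irreducible with singular locus $\pi^{-1}(o)$. The Milnor number of $g$ at $o$ is at most $(d-1)(m-1)$, the Milnor number of $t^d+x^m$. So $\tau\leq Cd^{4/3}$, and Lemma \ref{lem:excess} applies.
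\end{proof}

\begin{rem}
For singularities of bounded size, \eqref{eq:cond} allows $\tau$ of order $d^2$. This order cannot be raised in general either. For $p\geq3$, the plane curves of degree $6p$ with $6p^2$ cusps form a reducible family with a component of excess dimension; see \cite{GLSsurvey} for these examples of Segre and Shustin.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of algebraic curves, Vol.~I}, Springer, 1985.

\bibitem{BS} D. Bayer and M. Stillman, \emph{A criterion for detecting $m$-regularity}, Invent. Math. \textbf{87} (1987), 1--11.

\bibitem{BGM} A. Bigatti, A. V. Geramita and J. C. Migliore, \emph{Geometric consequences of extremal behavior in a theorem of Macaulay}, Trans. Amer. Math. Soc. \textbf{346} (1994), 203--235.

\bibitem{dPW} A. A. du Plessis and C. T. C. Wall, \emph{Singular hypersurfaces, versality, and Gorenstein algebras}, J. Algebraic Geom. \textbf{9} (2000), 309--322.

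\bibitem{Go} G. Gotzmann, \emph{Eine Bedingung f\"ur die Flachheit und das Hilbertpolynom eines graduierten Ringes}, Math. Z. \textbf{158} (1978), 61--70.

\bibitem{GG} A. Gourevitch and D. Gourevitch, \emph{Geometry of obstructed equisingular families of projective hypersurfaces}, arXiv:0803.2026.

\bibitem{GK} G.-M. Greuel and U. Karras, \emph{Families of varieties with prescribed singularities}, Compositio Math. \textbf{69} (1989), 83--110.

\bibitem{GLS} G.-M. Greuel, C. Lossen and E. Shustin, \emph{Castelnuovo function, zero-dimensional schemes and singular plane curves}, J. Algebraic Geom. \textbf{9} (2000), 663--710.

\bibitem{GLSsurvey} G.-M. Greuel, C. Lossen and E. Shustin, \emph{Equisingular families of projective curves}, arXiv:math/0612310.

\bibitem{Ha} J. Harris, \emph{On the Severi problem}, Invent. Math. \textbf{84} (1986), 445--461.

\bibitem{Ke1} T. Keilen, \emph{Irreducibility of equisingular families of curves}, arXiv:math/0108089.

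\bibitem{Ke2} T. Keilen, \emph{Irreducibility of equisingular families of curves: improved conditions}, arXiv:math/0212090.

\bibitem{LT} J. Li and Y.-J. Tzeng, \emph{Universal polynomials for singular curves on surfaces}, Compos. Math. \textbf{150} (2014), 1169--1182.

\bibitem{Re} J. V. Rennemo, \emph{Universal polynomials for tautological integrals on Hilbert schemes}, Geom. Topol. \textbf{21} (2017), 253--314.

\bibitem{Sh} E. Shustin, \emph{Analytic order of singular and critical points}, Trans. Amer. Math. Soc. \textbf{356} (2004), 953--985.

\bibitem{ST} E. Shustin and I. Tyomkin, \emph{Versal deformation of algebraic hypersurfaces with isolated singularities}, Math. Ann. \textbf{313} (1999), 297--314.

\bibitem{To} J.-C. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables. I}, Ann. Inst. Fourier \textbf{18} (1968), 177--240.

\end{thebibliography}

\end{document}
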